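\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}

\title[Uniform expansion for post-critically algebraic maps]
{Uniform expansion along cycles and invariant measures of post-critically algebraic endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
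\thanks{2020 Mathematics Subject Classification: 32H50, 37F80.}
\thanks{\textit{Keywords: holomorphic endomorphisms, periodic points, eigenvalues, Lyapunov exponents.}}

\begin{document}

\begin{abstract}
Let $f$ be a post-critically algebraic endomorphism of $\PP^n$ of degree at least two. Le proved, first for $n=2$ and recently for all $n$, that the nonzero eigenvalues of $f$ along periodic cycles have modulus greater than one. We prove that there is a constant $\kappa>1$ such that, along every cycle of period $m$, they have modulus at least $\kappa^m$. More generally, every Lyapunov exponent of every ergodic invariant measure is either $-\infty$ or at least $\log\kappa$. We also prove that the non-wandering set is the closure of the set of periodic points, and that it splits into disjoint compact sets according to the number of nonzero eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

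\section{Introduction}

Let $f$ be a holomorphic endomorphism of $\PP^n$ of degree $d\ge2$, with critical locus $C_f$. One says that $f$ is \emph{post-critically algebraic} (PCA), or post-critically finite, when
\[PC(f)=\bigcup_{j\ge1}f^j(C_f)\]
is an algebraic hypersurface. If $z$ is periodic of period $m$, the \emph{eigenvalues along its cycle} are those of $D_zf^m$. The corresponding quantities for an invariant probability measure $\mu$ are the \emph{Lyapunov exponents}
\[\chi_i(z)=\lim_{j\to\infty}\frac1j\log s_i(D_zf^j)\in[-\infty,+\infty),\qquad 1\le i\le n,\]
where $s_1\ge\dots\ge s_n$ are the singular values for the Fubini--Study metric. By Oseledets' theorem \cite{Rue79}, these limits exist $\mu$-almost everywhere, and they are constant if $\mu$ is ergodic. The exponents of the measure equidistributed on a cycle of period $m$ are the numbers $\frac1m\log|\lambda|$, where $\lambda$ runs over the eigenvalues along the cycle.

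When $n=1$, every cycle of a PCA map is superattracting or repelling. In fact such a map expands an orbifold metric near its Julia set \cite[\S19]{Mil06}, so the repelling cycles repel at a uniform rate. The first statement is now known in every dimension \cite{Le26}. This article is about the second one.

\begin{question}
Let $f$ be a PCA endomorphism of $\PP^n$, $n\ge2$. Do the nonzero eigenvalues along cycles grow at a uniform exponential rate with the period? Does this expansion extend to all invariant measures?
\end{question}

We answer both parts positively, with no assumption on $n$ or on the singularities of $PC(f)$.

\begin{theorem}\label{main}
Let $f$ be a PCA endomorphism of $\PP^n$ of degree $d\ge2$. There exists $\kappa>1$ such that:
\begin{enumerate}
\item every eigenvalue $\lambda$ along a cycle of period $m$ satisfies $\lambda=0$ or $|\lambda|\ge\kappa^m$;
\item every Lyapunov exponent $\chi$ of an ergodic invariant probability measure satisfies $\chi=-\infty$ or $\chi\ge\log\kappa$.
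\end{enumerate}
\end{theorem}

The constant $\kappa$ cannot depend only on $n$ and $d$. Indeed, the map $[z_0^2+cz_n^2:z_1^2:\dots:z_n^2]$ is PCA for parameters $c$ arbitrarily close to $1/4$, and it has a fixed point with eigenvalue $1+\sqrt{1-4c}$.

The proof also locates the cycles and measures with a given number of expanding directions.

\begin{definition}
A subvariety $Z\subset\PP^n$ is \emph{superattracting} if there is an iterate $F$ of $f$ such that $F(Z)=Z$ and $\rank D_zF\le\dim Z$ for every $z\in Z$.
\end{definition}

Here $D_zF$ acts on the whole of $T_z\PP^n$. The space $\PP^n$ is superattracting, and a point is superattracting when it is periodic and all its eigenvalues vanish.

\begin{theorem}\label{structure}
A PCA endomorphism $f$ of $\PP^n$ of degree $d\ge2$ has finitely many superattracting subvarieties. Let $A_k$ be the union of those of dimension at most $k$, with $A_{-1}=\emptyset$. Let $K_k$ be the set of points of $A_k$ whose orbit does not converge to $A_{k-1}$. Then:
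\begin{enumerate}
\item the non-wandering set of $f$ is the disjoint union of the compact sets $K_0,\dots,K_n$;
\item an ergodic measure has exactly $k$ finite exponents if and only if it is carried by $K_k$;
\item $K_k$ is the closure of the set of periodic points with exactly $k$ nonzero eigenvalues, counted with multiplicity;
\item $K_n$ is the support of the measure of maximal entropy.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{expanding}
Let $f$ and $\kappa$ be as in Theorem \ref{main}, and let $K$ be a compact set with $f(K)\subset K$ and $K\cap C_f=\emptyset$. For every $\kappa'\in(1,\kappa)$ there is $c>0$ such that $\|D_zf^m(v)\|\ge c\,\kappa'^m\|v\|$ for all $z\in K$, $v\in T_z\PP^n$ and $m\ge0$.
\end{corollary}

Let us compare these statements with earlier work. After partial results of Forn\ae ss--Sibony \cite{FS94}, Ueda \cite{Ued98}, Jonsson \cite{Jon98} and Astorg \cite{Ast20}, Le \cite{Le19} proved the alternative ``$\lambda=0$ or $|\lambda|>1$'' for $n=2$, and for cycles outside $PC(f)$ in any dimension. He extended it to a special class of maps in \cite{Le22}, and to all PCA endomorphisms in \cite{Le26}. The last paper also treats polarized endomorphisms of normal varieties, which we do not consider. Sun and Zhao \cite{SZ26} proved that the Fatou set consists of superattracting basins. They also attached to each periodic point its \emph{algebraic core}. This is a subvariety which is superattracting in the above sense, smooth at the point, and tangent there to the directions with nonzero eigenvalues \cite[Theorem B]{SZ26}. The role of superattracting subvarieties in all dimensions is thus their discovery. For $n=2$, Ji \cite{Ji20} proved that invariant compact sets without critical points are expanding. He also described the non-wandering set under a hypothesis which follows from \cite[Theorem B]{SZ26}.

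The proofs in \cite{Le19,Le26} treat one cycle at a time, and exclude a neutral eigenvalue by studying a rotation disc centered on the cycle. They give no bound uniform in the cycle and do not apply to nonperiodic orbits. To our knowledge, Theorem \ref{main} is new for every $n\ge2$, while the description of the non-wandering set and Corollary \ref{expanding} are new for $n\ge3$. We do not use the results of \cite{Le19,Le26,SZ26}, so we obtain in particular another proof of Le's theorem on $\PP^n$.

Our approach is a descending induction which starts from $\PP^n$. On a superattracting subvariety $Z$, we construct an algebraic set $A\subsetneq Z$ outside which the iterates have bounded ramification. There are then two regions to study.

Near $A$, a volume estimate shows that the components of $A$ are again superattracting (Proposition \ref{near}). This allows the induction to continue.

Away from $A$, the preimages in $Z$ of small balls shrink exponentially (Proposition \ref{shrink}). The main point is a maximum principle, which shows that no limit of inverse branches fixes a curve. It needs no periodic point.

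\textbf{Structure of the article:} Section \ref{sec:cov} collects properties of coverings branched over a fixed set. Sections \ref{sec:near} and \ref{sec:away} treat the two regions above. In Section \ref{sec:final} we prove Theorems \ref{main} and \ref{structure} and Corollary \ref{expanding}.

\textbf{Notations:}
\begin{itemize}
\item Varieties and subvarieties are projective and irreducible. Algebraic sets may be reducible. We write $\Reg X$ and $\Sing X$ for the regular and singular loci.
\item $\dist([w],[w'])=\|w\wedge w'\|/(\|w\|\|w'\|)\le1$ is the chordal distance on a projective space. By convention, $\dist(z,\emptyset)=1$.
\item A \emph{section} of a map $h$ over a set $O$ is a map $\tau$ defined on $O$ with $h\circ\tau=\mathrm{Id}_O$.
\item $c$ and $C$ denote positive constants which may change from line to line.
\end{itemize}

\section{Branched coverings with a fixed branch set}\label{sec:cov}

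Let $h:X'\to X$ be a finite surjective morphism of normal varieties. We use the following standard facts (see \cite{GR84}). A connected open subset of a normal variety remains connected when a nowhere dense analytic subset is removed. The map $h$ is open. It has a local degree $e_h(x)\ge1$ at each point, which is multiplicative under composition and equals $1$ exactly where $h$ is locally biholomorphic.

If $W\subset X$ is open and connected and $V$ is a component of $h^{-1}(W)$, then $h(V)=W$. The number of points of $V$ over $y\in W$, counted with local degrees, does not depend on $y$; we call it the \emph{degree} of $V$. If $u$ is holomorphic on $V$, the coefficients of
\begin{equation}\label{charpoly}
P_u(y,T)=\prod_{x\in V\cap h^{-1}(y)}(T-u(x))^{e_h(x)}
\end{equation}
are holomorphic on $W$.

The sets $\{e_h\ge q\}$ are algebraic. Indeed, if $V$ is small and embedded in an affine space, then $e_h(x)\ge q$ if and only if $u(x)$ is a root of order at least $q$ of $P_u(h(x),\cdot)$ for every linear form $u$. This is an analytic condition, and Chow's theorem applies. The sets $\{y:\#h^{-1}(y)\le q\}$ are also algebraic, since they are constructible and closed.

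We regard $X$ as a compact semialgebraic subset of a Euclidean space, with distance $\dist_X$. We need two results of real algebraic geometry.
\begin{itemize}
\item \emph{Triangulation} \cite[Theorem 9.2.1]{BCR98}. Given finitely many algebraic subsets of $X$, there is a finite semialgebraic triangulation of $X$ \emph{compatible} with them, meaning that each is a union of open simplices.
\item \emph{\L ojasiewicz's inequality} \cite[Corollary 2.6.7]{BCR98}. If $u,v$ are continuous semialgebraic functions on a compact semialgebraic set and $u^{-1}(0)\subset v^{-1}(0)$, then $|v|^a\le C|u|$ for some $a,C>0$.
\end{itemize}
The \emph{star} $\St\sigma$ of an open simplex $\sigma$ is the union of the open simplices whose closure contains $\sigma$. It is open and connected.

Fix an algebraic set $\Delta\subsetneq X$ containing $\Sing X$, and a triangulation compatible with $\Delta$. We call $h$ a \emph{$\Delta$-covering} if it is locally biholomorphic over $X\setminus\Delta$. The first lemma is essentially due to Ueda \cite[Lemma 3.8]{Ued98}.

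\begin{lemma}\label{star}
Let $h$ be a $\Delta$-covering and let $y$ belong to an open simplex $\sigma$. Every component $V$ of $h^{-1}(\St\sigma)$ contains exactly one point $x$ over $y$. In particular, the degree of $V$ is $e_h(x)$.
\end{lemma}

\begin{proof}
For $0<t\le1$, let $S_t$ be the image of $\St\sigma$ under the homothety with center $y$ and ratio $t$, in barycentric coordinates. The sets $S_t$ form a basis of open neighborhoods of $y$. These homotheties send each open simplex of the star into itself, so the inclusion of $S_t\setminus\Delta$ in $\St\sigma\setminus\Delta$ is a homotopy equivalence.

The set $V\setminus h^{-1}(\Delta)$ is a connected unramified covering of $\St\sigma\setminus\Delta$. Hence $V\cap h^{-1}(S_t\setminus\Delta)$ is connected. It is dense in $V\cap h^{-1}(S_t)$, which is therefore connected. For small $t$, this last set has at least $\#(V\cap h^{-1}(y))$ components.
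\end{proof}

For the iterates of a PCA map of $\PP^n$, part (a) of the next lemma is essentially \cite[Lemma 2.3.1]{SZ26}.

\begin{lemma}\label{strata}
There exist a finite family $\mathcal S$ of subvarieties of $X$ and, for each subvariety $Y\subset X$, a dense Zariski open set $Y^\circ\subset\Reg Y$, such that the following holds for every $\Delta$-covering $h:X'\to X$.
\begin{itemize}
\item[(a)] If $O$ is a coordinate ball of $Y^\circ$, then $h^{-1}(O)$ is the disjoint union of the images of finitely many holomorphic sections over $O$.
\item[(b)] If a subvariety $T\subset X'$ coincides with $\{e_h\ge e_h(x)\}$ near its general point $x$, then $h(T)\in\mathcal S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the finite family of algebraic subsets of $X$ which are unions of open simplices. Let $\mathcal S$ consist of their irreducible components. Given $Y$, let $\widetilde Y$ be the smallest member of $\mathcal A$ containing $Y$. Obtain $Y^\circ$ by removing from $\Reg Y$ all members of $\mathcal A$ which do not contain $Y$.

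Let $y\in Y^\circ$ and $q=\#h^{-1}(y)$. By Lemma \ref{star}, the function $\#h^{-1}$ is constant on open simplices, so $\{\#h^{-1}\le q\}$ belongs to $\mathcal A$. It contains $y$, hence $Y$, hence $\widetilde Y$.

Choose a connected neighborhood $W$ of $y$ such that $h^{-1}(W)$ has $q$ components. A point of $W\cap\widetilde Y$ has a preimage in each of them, and at most $q$ preimages in all. So it has exactly one in each component, where the local degree is the degree of that component. Thus $h^{-1}(W\cap\widetilde Y)$ is the disjoint union of $q$ sections along which $e_h$ is constant. They are continuous because $h$ is proper. Over the manifold $W\cap Y^\circ$ they have analytic graphs, so they are holomorphic. This proves (a), since $O$ is simply connected.

For (b), put $Y=h(T)$ and take $x\in T$ general, so that $y=h(x)\in Y^\circ$. Near $y$, the section over $\widetilde Y$ passing through $x$ takes its values in $T$. Hence $\widetilde Y=Y$ near $y$, and $Y$ is an irreducible component of $\widetilde Y$.
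\end{proof}

\section{Dynamics near the set of unbounded ramification}\label{sec:near}

From now on $f$ is PCA. In this section and the next, $Z$ is a superattracting subvariety of dimension $k\ge1$, and $F$ is an iterate of $f$ with $F(Z)=Z$ and $\rank DF\le k$ on $Z$. Let $\nu:X\to Z$ be the normalization. Let $g:X\to X$ be the finite surjective morphism such that $\nu\circ g=F\circ\nu$.

\begin{proposition}\label{near}
After replacing $F$ by an iterate, there exist a possibly empty algebraic set $A=A(Z)\subsetneq Z$ and constants $M,C$ such that:
\begin{itemize}
\item[(a)] $e_{g^m}(x)\le M$ whenever $\nu(g^m(x))\notin A$;
\item[(b)] $\dist(F(z),A)\le C\dist(z,A)^2$ for all $z\in\PP^n$;
\item[(c)] every irreducible component of $A$ is superattracting and is mapped onto itself by $F$.
\end{itemize}
\end{proposition}

The hypotheses on $F$ and these conclusions all persist when $F$ is replaced by an iterate.

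\subsection{Strategy of the proof}
\begin{itemize}
\item[Step 1.] We show that all iterates of $g$ are branched over one algebraic set, and that $Z$ attracts nearby points quadratically.
\item[Step 2.] We construct $A$ and prove (a).
\item[Step 3.] We show that the rank of an iterate of $F$ is less than $k$ along $A$.
\item[Step 4.] We estimate the distortion of preimages of bounded degree.
\item[Step 5.] We compare the volume of a small ball near $A$ with the volume of its preimage, and deduce (b) and (c).
\end{itemize}

\subsection{Dynamics along and transverse to $Z$}
For $x\in X$, let $Z_x$ be the image under $\nu$ of the germ $(X,x)$. It is an irreducible germ of dimension $k$ with normalization $(X,x)$, and $F(Z_x)=Z_{g(x)}$. The following fact is also in \cite[Lemma 2.3.2]{SZ26}.

\begin{lemma}\label{boundary}
There is an algebraic set $\Delta\subsetneq X$ containing $\Sing X$ such that every $g^m$ is a $\Delta$-covering.
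\end{lemma}

\begin{proof}
The maps $F^m$ are $PC(f)$-coverings of $\PP^n$. Let $Z^\circ$ be given by Lemma \ref{strata}, and set $\Delta=\nu^{-1}(Z\setminus Z^\circ)$. If $g^m(x)\notin\Delta$, then $Z_x$ is contained in the image of a section of $F^m$ over a ball of $Z^\circ$. By dimension, it is a germ of this image. So $F^m:Z_x\to Z_{g^m(x)}$ is an isomorphism of smooth germs, and $g^m$ is locally biholomorphic at $x$.
\end{proof}

\begin{lemma}\label{order}
If a holomorphic germ $u$ vanishes on $Z_{g^m(x)}$, then $u\circ F^m$ vanishes to order at least $2^m$ at every point of $Z_x$. Moreover, there are $l$ and $C$ such that
\[\dist(F^l(z),Z)\le C\dist(z,Z)^2\qquad\text{for all }z\in\PP^n.\]
\end{lemma}

\begin{proof}
At a general point $z$ of $Z_x$, the variety $Z$ is smooth at $z$ and at $F(z)$, and $F|_Z$ is locally biholomorphic. Since $\rank D_zF\le k$, the image of $D_zF$ is $T_{F(z)}Z$. Local equations of $Z$ at $F(z)$ therefore pull back to functions vanishing to order at least $2$ at $z$. Hence, if $u$ vanishes to order $j$ along $Z_{g(x)}$, then $u\circ F$ vanishes to order $2j$ at general points of $Z_x$, and by continuity at all its points. The first assertion follows by induction.

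Let $Q_i$ be finitely many homogeneous equations of $Z$, and put $v([w])=\max_i|Q_i(w)|$ for $\|w\|=1$. Taylor's formula gives $v\circ F^l\le C_l\dist(\cdot,Z)^{2^l}$. \L ojasiewicz's inequality gives $\dist(\cdot,Z)^a\le Cv$ for some $a$. It suffices to take $2^l\ge2a$.
\end{proof}

\subsection{Bounded ramification}
Let $\mathcal S$ be the family given by Lemma \ref{strata} for $(X,\Delta)$. Consider the members of $\mathcal S$ which are periodic under $g$ and on which $e_g\ge2$ everywhere. Let $U$ be the union of their forward orbits. It is a proper algebraic subset of $X$, and $g(U)=U$. We define
\[A=\nu(U).\]

\begin{lemma}\label{bounded}
There is $M$ such that $e_{g^m}(x)\le M$ whenever $g^m(x)\notin U$.
\end{lemma}

\begin{proof}
For $0\le i\le m$, consider the algebraic set
\[E_i=\{x'\in X: e_g(g^j(x'))\ge e_g(g^j(x))\text{ for all }0\le j<i\}.\]
These sets decrease and contain $x$. Starting with $i=m$, choose irreducible components $T_i$ of $E_i$ such that $x\in T_m\subset\dots\subset T_0=X$.

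Let $x'$ be a general point of $T_i$. Since $x\in T_i$, we have $e_g(g^j(x'))=e_g(g^j(x))$ for $j<i$. Each factor $e_g\circ g^j$ of $e_{g^i}$ is upper semicontinuous. So, near $x'$,
\[T_i=E_i=\{e_{g^i}\ge e_{g^i}(x')\}.\]
By Lemma \ref{strata}(b), $g^i(T_i)\in\mathcal S$.

By dimension, $\{0,\dots,m\}$ splits into at most $k+1$ intervals on which $T_i$ is constant. Let $[i_0,i_1]$ be one of them, with $T_i=T$. Put $s=\#\mathcal S$ and suppose that $i_0+s\le i<i_1$. Two of the varieties $g^{i_0}(T),\dots,g^{i_0+s}(T)$ coincide, so $g^i(T)\in\mathcal S$ is periodic. Since $T\subset E_{i+1}$, we have $e_g\ge e_g(g^i(x))$ on $g^i(T)$. If $e_g(g^i(x))\ge2$, then $g^i(x)\in U$, and so $g^m(x)\in U$, which is excluded.

Thus at most $(k+1)(s+1)$ factors of $e_{g^m}(x)$ differ from $1$. We may take $M=(\deg g)^{(k+1)(s+1)}$.
\end{proof}

This proves Proposition \ref{near}(a). Keeping $U$ fixed, we replace $F$ by an iterate so that every irreducible component of $U$ is mapped onto itself by $g$, and $e_g\ge2$ on $U$.

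\subsection{The rank drops along $A$}
We use the strong approximation theorem \cite{Wav75,PP75}, combined with Artin's theorem \cite{Art68}, in the following form. \emph{Let $u_1,\dots,u_r$ be holomorphic germs $(\C^n,0)\to(\C,0)$, and let $k\ge1$. There is $j$ with the following property. If $\gamma_0:(\C^k,0)\to(\C^n,0)$ is holomorphic and all $u_i\circ\gamma_0$ vanish to order at least $j$, then there is a holomorphic germ $\gamma$ with the same $1$-jet as $\gamma_0$ such that all $u_i\circ\gamma$ vanish identically.}

\begin{lemma}\label{rank}
There is $m\ge1$ such that $\rank D_zF^m<k$ for all $z\in A$.
\end{lemma}

\begin{proof}
Let $Y$ be an irreducible component of $U$. The algebraic sets
\[R_m=\{x\in Y:\rank D_{\nu(x)}F^m<k\}\]
increase with $m$. Suppose that none of them equals $Y$. By Baire's theorem there is $y\in Y$ outside all the sets $g^m(R_{m+1})$. Choose $x_m\in Y$ with $g^m(x_m)=y$. As $x_m\notin R_{m+1}$, there is a germ $\iota_m:(\C^k,0)\to(\PP^n,\nu(x_m))$ such that $F^{m+1}\circ\iota_m$ is an immersion.

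Put $\gamma_m=F^m\circ\iota_m$. By Lemma \ref{order}, the equations of $Z_y$, composed with $\gamma_m$, vanish to order at least $2^m$. For $m$ large, strong approximation gives $\gamma:(\C^k,0)\to Z_y$ with the same $1$-jet as $\gamma_m$. Then $\gamma$ and $F\circ\gamma$ are immersions into $Z_y$ and $Z_{g(y)}$, which are irreducible of dimension $k$. So these germs are smooth and $F:Z_y\to Z_{g(y)}$ is an isomorphism. This gives $e_g(y)=1$, a contradiction.
\end{proof}

After replacing $F$ by an iterate, $\bigwedge^kDF$ vanishes on $A$. Therefore
\begin{equation}\label{jac}
\Bigl\|\bigwedge\nolimits^kD_zF\Bigr\|\le C\dist(z,A)\qquad\text{for all }z\in\PP^n.
\end{equation}

\subsection{Distortion of preimages of bounded degree}
Let $\widehat F$ be a homogeneous polynomial lift of $F$ to $\C^{n+1}$, of degree $d_F$. Its Green function $G=\lim d_F^{-m}\log\|\widehat F^m\|$ is continuous on $\C^{n+1}\setminus\{0\}$ and satisfies (see \cite{DS10})
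\begin{equation}\label{green}
G\circ\widehat F=d_FG,\qquad G(\alpha w)=G(w)+\log|\alpha|,\qquad \bigl|G(w)-\log\|w\|\bigr|\le C.
\end{equation}

Choose a linear map $L:\C^{n+1}\to\C^{k+1}$ whose kernel meets the cone over $Z$ only at $0$. It induces a projection $Z\to\PP^k$, whose composition with $\nu$ is a finite surjective morphism $\pi:X\to\PP^k$. For a unit vector $v\in\C^{k+1}$ and $0<\rho\le1$, define the ball
\[B([v],\rho)=\{[v+\zeta]:\zeta\perp v,\ \|\zeta\|<\rho\}.\]
For $y\in X$, let $W(y,\rho)$ be the component of $\pi^{-1}(B(\pi(y),\rho))$ containing $y$. For $x\in X$, let $V_m(x,\rho)$ be the component of $g^{-m}(W(g^m(x),\rho))$ containing $x$. By the degree of $V_m(x,\rho)$ we always mean its degree for the map $\pi\circ g^m$.

For $x\in X$ and $E\subset X$, we write
\[\delta(x)=\dist(\nu(x),A),\qquad |E|=\diam\nu(E)\le1.\]
There are $c,C,\beta>0$ such that
\begin{gather}
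E\text{ connected},\ y\in E,\ |E|\le c\rho\ \Longrightarrow\ E\subset W(y,\rho),\label{small1}\\
\diam_XW(y,\rho)\le C\rho^\beta.\label{small2}
\end{gather}
The first property holds because the projection is Lipschitz on $Z$. For the second, the function $(y,y')\mapsto\dist_X(y',\pi^{-1}(\pi(y)))$ is semialgebraic, and it is continuous because $\pi$ is open and proper. By \L ojasiewicz's inequality it is at most $C\dist(\pi(y),\pi(y'))^\beta$. So the connected set $W(y,\rho)$ is covered by $\deg\pi$ balls of radius $C\rho^\beta$, which gives \eqref{small2}. In particular, a connected set $E$ has small diameter in $X$ as soon as $|E|$ is small.

Part (a) below is a multivalued form of Ueda's normality argument \cite[Theorem 2.1]{Ued98}.

\begin{lemma}\label{distortion}
For every $N$ there is $C_N$ such that the following holds whenever $V=V_m(x,\rho)$ has degree $q\le N$. Put $B=B(\pi(g^m(x)),\rho)$.
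\begin{itemize}
\item[(a)] There is a holomorphic map $\Phi:B\to\Sym^q\C^{n+1}$ with $C_N^{-1}\le\|\Phi\|\le C_N$, such that $\Phi(b)$ is a product of $q$ vectors representing the points $\nu(x')$, where $x'$ runs over the points of $V$ above $b$, with multiplicity.
\item[(b)] For $0<\eps\le1$, we have $|V_m(x,\eps\rho)|\le C_N\,\eps^{1/N}|V_m(x,\rho)|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $x'\in V$ above $b=[v+\zeta]$, choose $w(x')\in\C^{n+1}$ representing $\nu(x')$ with $L(\widehat F^m(w(x')))=v+\zeta$. This vector is unique up to a $d_F^m$-th root of unity, and can locally be chosen holomorphic in $x'$. The norm of $\widehat F^m(w(x'))$ lies between two positive constants. By \eqref{green}, so does the norm of $w(x')$.

Let $\Phi(b)$ be the product of the vectors $w(x')$ over the fiber, with multiplicity. By compactness, the norm of a product of $q$ vectors is comparable to the product of their norms, which gives the bounds. Each local determination of $\Phi$ is continuous, and holomorphic off the branch locus, hence holomorphic. Two determinations differ by a locally constant root of unity. As $B$ is simply connected, there is a global determination.

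(b) Identify $B$ with the unit ball by scaling. By (a) and the Schwarz lemma, $\|\Phi(b)-\Phi(0)\|\le2C_N\|b\|$. The product map from the $q$-th symmetric power of $\PP^n$ to $\mathbb P(\Sym^q\C^{n+1})$ is continuous and injective, so its inverse is uniformly continuous. Hence, for small $\theta$, the connected set $\nu(V_m(x,\theta\rho))$ lies in a small neighborhood of a set of at most $N$ points. We can therefore fix $\theta\in(0,1)$, independent of $m$, $x$ and $\rho$, such that $V'=V_m(x,\theta\rho)$ satisfies $|V'|\le1/2$. The estimate is trivial for $\eps\ge\theta$, so let $\eps=\eps'\theta$ with $\eps'<1$.

The set $\nu(V')$ lies in a fixed bounded part of a unitary affine chart centered at $\nu(x)$, where the Euclidean and chordal distances are comparable. Let $u$ be a coordinate of this chart, composed with $\nu$. Then $|u|\le R:=C|V'|$ on $V'$. Rescale the ball below $V'$ to the unit ball, and form the polynomial $P_u(b,T)$ of \eqref{charpoly} for $\pi\circ g^m|_{V'}$. Its degree is some $q'\le N$.

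Let $x'\in V_m(x,\eps\rho)$ and $T=u(x')$. The function $P_u(\cdot,T)$ is bounded by $(2R)^{q'}$ and vanishes at a point of norm less than $\eps'$. By the Schwarz lemma, $|P_u(0,T)|\le2(2R)^{q'}\eps'$. So $T$ is within $4R\,\eps'^{1/N}$ of a root of $P_u(0,\cdot)$. The connected set $u(V_m(x,\eps\rho))$ thus has diameter at most $8NR\,\eps'^{1/N}$. This proves (b).
\end{proof}

We now fix a triangulation of $X$ compatible with $\Delta$ and $\nu^{-1}(A)$.

\begin{lemma}\label{radius}
There exist $N$, $a>0$ and $c_0\in(0,1]$ such that $V_m(x,\rho)$ has degree at most $N$ whenever $0<\rho\le c_0\,\delta(g^m(x))^a$.
\end{lemma}

\begin{proof}
Put $\ell(y)=\max_\sigma\dist_X(y,X\setminus\St\sigma)$, where $\sigma$ runs over the open simplices disjoint from $\nu^{-1}(A)$. This function is continuous, semialgebraic, and positive where $\delta>0$. By \L ojasiewicz's inequality it is bounded below by a constant times a power of $\delta$. Using \eqref{small2}, we can choose $c_0$ and $a$ so that $W(y,c_0\delta(y)^a)$ lies in the star of such a simplex whenever $\delta(y)>0$. By Lemmas \ref{star} and \ref{bounded}, the components of the preimage of this star under $g^m$ have degree at most $M$. Take $N=M\deg\pi$.
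\end{proof}

\subsection{End of the proof}
We may assume $A\ne\emptyset$. Fix an integer $m\ge2k(a+N)$. In this subsection, constants may depend on $m$.

Let $x\in X$ and $t=\delta(g^m(x))$, and suppose $t>0$. Put $\rho=c_0t^{a+N}$ and $V=V_m(x,\rho)$. Lemma \ref{radius} and Lemma \ref{distortion}(b), with $\eps=t^N$, give $|V|\le Ct$. Since $F$ is Lipschitz and $F(A)=A$, we have $\delta\circ g\le C\delta$. Hence $t\le C\delta(x)$, and $\delta\le C\delta(x)$ on each of $V,g(V),\dots,g^{m-1}(V)$. By \eqref{jac} and the chain rule,
\[\Bigl\|\bigwedge\nolimits^kDF^m\Bigr\|\le C\delta(x)^m\qquad\text{on }\nu(V).\]
The map $F^m$, followed by the linear projection, sends $\nu(V)\subset Z$ onto a ball of radius $\rho$ in $\PP^k$. Since $Z$ has finite $2k$-dimensional volume, the change of variables formula gives $\rho^{2k}\le C\delta(x)^{2m}$. In other words, $t^{k(a+N)}\le C\delta(x)^m$. By the choice of $m$,
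\begin{equation}\label{inside}
\dist(F^m(z),A)\le C\dist(z,A)^2\qquad\text{for all }z\in Z.
\end{equation}

Now let $z\in\PP^n$. Take $l$ as in Lemma \ref{order}, and let $z'\in Z$ be a point nearest to $F^l(z)$. Since $A\subset Z$, we have $\dist(F^l(z),z')\le C\dist(z,A)^2$, and hence $\dist(z',A)\le C\dist(z,A)$. By \eqref{inside},
\[\dist(F^{m+l}(z),A)\le C\dist(F^l(z),z')+\dist(F^m(z'),A)\le C\dist(z,A)^2.\]
Replacing $F$ by $F^{m+l}$ gives (b).

Finally, let $Z'$ be an irreducible component of $A$. By construction $F(Z')=Z'$. For general $z\in Z'$, the point $F(z)$ is a smooth point of $A$, and (b) forces the image of $D_zF$ to lie in $T_{F(z)}Z'$. So $\rank DF\le\dim Z'$ on a dense subset of $Z'$, hence on all of $Z'$. This proves (c) and completes the proof of Proposition \ref{near}. \qed

\section{Dynamics outside the set of unbounded ramification}\label{sec:away}

We keep the notation of Section \ref{sec:near}, with $F$ as in Proposition \ref{near}. By part (b) of that proposition, there is $\eta_0\in(0,1)$ such that
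\begin{equation}\label{trap}
\delta(x)<\eta_0\ \Longrightarrow\ \delta(g(x))\le\delta(x)/2.
\end{equation}
For $0<\eta\le\eta_0$, the compact set $X_\eta=\{\delta\ge\eta\}$ therefore satisfies $g^{-1}(X_\eta)\subset X_\eta$.

\begin{proposition}\label{shrink}
For every $\eta\in(0,\eta_0]$ there exist $r>0$, $C>0$ and $\kappa>1$ such that
\[|V_m(x,r)|\le C\kappa^{-m}\qquad\text{whenever }g^m(x)\in X_\eta.\]
\end{proposition}

\subsection{Strategy of the proof}
\begin{itemize}
\item[Step 1.] We show that, over the general part of any subvariety, a limit of inverse branches has only isolated fixed points.
\item[Step 2.] We show that $|V_m(x,r)|$ tends to $0$ uniformly. Otherwise, a recurrence argument produces a limit of inverse branches which contradicts Step 1.
\item[Step 3.] We use Lemma \ref{distortion} to make the convergence exponential.
\end{itemize}
The idea of producing sets fixed by limit maps goes back to Ueda \cite{Ued98,Ued99}. Step 3 follows the usual argument for semi-hyperbolic maps in dimension one (see \cite{CJY94}).

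\subsection{Limits of inverse branches fix no curve}
Let $Y\subset X$ be a subvariety of positive dimension, not necessarily invariant. Let $Y^\circ$ be given by Lemma \ref{strata} for $(X,\Delta)$. We shrink $Y^\circ$ so that $\nu|_{Y^\circ}$ is an immersion. We then choose a homogeneous polynomial $Q$ vanishing on $\nu(Y\setminus Y^\circ)$ but not identically on $\nu(Y)$, and shrink $Y^\circ$ again so that
\[Y^\circ=Y\setminus\nu^{-1}(\{Q=0\}).\]

\begin{lemma}\label{nocurve}
Let $O$ be a coordinate ball of $Y^\circ$, and let $\tau_j:O\to X$ be holomorphic sections of $g^{l_j}$, with $l_j\to\infty$. Then the sequence $(\nu\circ\tau_j)$ is normal. For every limit map $\tau:O\to\PP^n$, the set $\{y\in O:\tau(y)=\nu(y)\}$ is discrete.
\end{lemma}

\begin{proof}
Let $\hat\nu:O\to\C^{n+1}\setminus\{0\}$ be a holomorphic lift of $\nu|_O$. Since $O$ is simply connected, $\nu\circ\tau_j$ has a holomorphic lift $\hat\tau_j$ with $\widehat F^{l_j}\circ\hat\tau_j=\hat\nu$. Then $G\circ\hat\tau_j=d_F^{-l_j}G\circ\hat\nu$ tends to $0$ locally uniformly. By \eqref{green} and Montel's theorem, the sequence is normal, and every limit map $\tau$ has a holomorphic lift $\hat\tau$ with
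\begin{equation}\label{zero}
G\circ\hat\tau=0.
\end{equation}

Let $\Lambda\subset Y^\circ$ be the union of the positive-dimensional irreducible components of the analytic sets $\{\tau=\nu\}$, taken over \emph{all} choices of $O$, $(l_j)$, $(\tau_j)$ and $\tau$. Suppose that $\Lambda\ne\emptyset$. Define $\psi:Y\to[-\infty,+\infty)$ by
\[\psi(y)=\log\|w\|+\log|Q(w)|-(1+\deg Q)\,G(w),\qquad[w]=\nu(y).\]
This does not depend on the choice of $w$. The function $\psi$ is continuous, bounded above, and finite exactly on $Y^\circ$. So $S=\sup_\Lambda\psi$ is finite, and there are points $y_i\in\Lambda$ with $\psi(y_i)\to S$ which converge to a point $y_*\in Y^\circ$.

Take a coordinate ball $O_*=\{\|\zeta\|<3\}$ of $Y^\circ$ centered at $y_*$, and a lift $\hat\nu$ on $O_*$. Since $\nu$ is an immersion there, we can fix $c>0$ such that $\log\|\hat\nu\|-c\|\zeta\|^2$ is plurisubharmonic on $\{\|\zeta\|<2\}$.

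Fix $i$ so large that $\|\zeta(y_i)\|<1$. By Lemma \ref{strata}(a), the germs at $y_i$ of the sections which put $y_i$ in $\Lambda$ extend to $O_*$. Passing to a subsequence, we get a limit map $\tau$ on $O_*$ and a positive-dimensional irreducible component $E$ of $\{\tau=\nu\}$ through $y_i$. The set $E$ is closed in $O_*$ and contained in $\Lambda$.

On $E$ we have $\hat\tau=\alpha\hat\nu$, where $\alpha$ is holomorphic and nowhere zero. By \eqref{zero}, $G\circ\hat\nu=-\log|\alpha|$ on $E$. Hence
\[\psi-c\|\zeta\|^2=\bigl(\log\|\hat\nu\|-c\|\zeta\|^2\bigr)+\log\bigl|\alpha^{1+\deg Q}\,Q\circ\hat\nu\bigr|\]
is plurisubharmonic on $E\cap\{\|\zeta\|<2\}$. By the maximum principle on analytic sets, there is $y_i'\in E$ with $\|\zeta(y_i')\|=1$ and
\[S-c\ge\psi(y_i')-c\ge\psi(y_i)-c\|\zeta(y_i)\|^2.\]
Letting $i\to\infty$ gives $S-c\ge S$, a contradiction.
\end{proof}

\subsection{Uniform shrinking}
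Fix $\eta\in(0,\eta_0]$. Choose $r>0$ so that $4r\le c_0(\eta/2)^a$ and $W(y,4r)\subset X_{\eta/2}$ for all $y\in X_\eta$. By Lemmas \ref{radius} and \ref{distortion}(b), for $y\in X_{\eta/2}$, $m\ge0$ and $0<\eps\le1$,
\begin{equation}\label{equi}
\text{every component $V$ of $g^{-m}(W(y,\eps r))$ satisfies }|V|\le C_N\eps^{1/N}.
\end{equation}
Set $\omega(m)=\sup\{|V_m(x,r)|:g^m(x)\in X_\eta\}$.

\begin{lemma}\label{uniform}
We have $\omega(m)\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Suppose not. Then there are $m_j\to\infty$ and points $x_j$ such that $g^{m_j}(x_j)\to y\in X_\eta$ and $|V_{m_j}(x_j,r)|$ stays away from $0$. For large $j$ we have $W(g^{m_j}(x_j),r)\subset W(y,2r)$. After changing $x_j$, we may thus assume that $g^{m_j}(x_j)=y$ and that $|V_{m_j}(x_j,2r)|$ stays away from $0$. We pass to subsequences freely below.

\emph{A nonconstant limit of sections.} The sets $V_j=V_{m_j}(x_j,4r)$ lie in $X_{\eta/2}$, and we may assume they have the same degree $q\le N$. The maps $\Phi_j$ of Lemma \ref{distortion}(a) converge on $B=B(\pi(y),4r)$ to a nowhere zero map $\Phi$. If its projectivization $[\Phi]$ were constant, the connected sets $\nu(V_{m_j}(x_j,2r))$ would lie in smaller and smaller neighborhoods of a finite set, and their diameters would tend to $0$. So $[\Phi]$ is not constant.

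Choose a ball $B'\subset B$ disjoint from $\pi(\Delta)$ and from the branch locus of $\pi$. Every $\pi\circ g^m$ is an unramified covering over $B'$. Let $\mathcal F$ be the family of all holomorphic sections over $B'$ of all these maps. It is equicontinuous, by Lemma \ref{distortion}(b) in degree one together with \eqref{small1} and \eqref{small2}. So its closure for locally uniform convergence is a compact metrizable space of holomorphic maps $B'\to X$. Since $[\Phi]$ is not constant on $B'$, we can choose sections $\xi_j:B'\to V_j$ of $\pi\circ g^{m_j}$ which converge to a nonconstant map.

\emph{Recurrence.} The maps $g^i\circ\xi_j$, $0\le i\le m_j$, belong to $\mathcal F$. Apply the pigeonhole principle in the compact space $\overline{\mathcal F}$ to those for which $i$ is a multiple of $\lfloor\sqrt{m_j}\rfloor$. We obtain integers $i_j\ge0$ and $l_j\to\infty$, with $i_j+l_j\le m_j$, such that
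\[\varphi_j=g^{i_j}\circ\xi_j\qquad\text{and}\qquad g^{l_j}\circ\varphi_j\]
converge to the same map $\varphi:B'\to X_{\eta/2}$. If $\varphi$ were constant, \eqref{equi} applied to $g^{i_j}$ would show that the limit of $(\xi_j)$ is constant. So $\varphi$ is not constant, and the Zariski closure $Y$ of $\varphi(B')$ is a subvariety of positive dimension.

\emph{A limit of inverse branches which fixes the image of $\varphi$.} Choose $b_0\in B'$ with $y_0=\varphi(b_0)\in Y^\circ$, and let $\sigma$ be the open simplex containing $y_0$. Take a coordinate ball $O$ of $Y^\circ$ with $y_0\in O\subset\St\sigma$. Take a small closed ball $B''$ around $b_0$ with $\varphi(B'')\subset O$. For large $j$, the set $\varphi_j(B'')$ lies in a component $V_j'$ of $g^{-l_j}(\St\sigma)$. By Lemmas \ref{star} and \ref{strata}(a), the set $V_j'\cap g^{-l_j}(O)$ is the image of a single holomorphic section $\tau_j$ of $g^{l_j}$ over $O$.

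Fix $b\in B''$, and let $\eps$ be so small that $W=W(\varphi(b),\eps r)$ lies in $\St\sigma$. For large $j$ we have $g^{l_j}(\varphi_j(b))\in W$. The component of $g^{-l_j}(W)$ containing $\varphi_j(b)$ lies in $V_j'$. It contains a preimage of $\varphi(b)$, which must be $\tau_j(\varphi(b))$. By \eqref{equi},
\[\dist\bigl(\nu(\tau_j(\varphi(b))),\nu(\varphi_j(b))\bigr)\le C_N\eps^{1/N}.\]
As $\eps$ is arbitrary, $\nu\circ\tau_j$ converges to $\nu$ at every point of $\varphi(B'')$. This set is connected and is not a point, which contradicts Lemma \ref{nocurve}.
\end{proof}

\subsection{End of the proof}
Fix $\eps\in(0,1)$ with $C_N\eps^{1/N}\le1/2$. By Lemma \ref{uniform} and \eqref{small1}, there is $m_0\ge1$ such that $V_{m_0}(x',r)\subset W(x',\eps r)$ whenever $g^{m_0}(x')\in X_\eta$.

Suppose that $g^{m+m_0}(x)\in X_\eta$. Then $x'=g^m(x)\in X_\eta$, and $g^m$ maps $V_{m+m_0}(x,r)$ into $V_{m_0}(x',r)\subset W(x',\eps r)$. Thus $V_{m+m_0}(x,r)\subset V_m(x,\eps r)$, and Lemma \ref{distortion}(b) gives
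\[|V_{m+m_0}(x,r)|\le\tfrac12|V_m(x,r)|.\]
So $\omega(m+m_0)\le\omega(m)/2$ for all $m$. Proposition \ref{shrink} follows, with $\kappa=2^{1/m_0}$. \qed

\section{Periodic cycles and invariant measures of post-critically algebraic endomorphisms of $\PP^n$}\label{sec:final}

\subsection{Invariant measures on a superattracting subvariety}
We keep the notation of Sections \ref{sec:near} and \ref{sec:away}. Let $r$ and $\kappa_Z>1$ be given by Proposition \ref{shrink} for $\eta=\eta_0$.

\begin{proposition}\label{exponents}
Let $\mu$ be an $F$-invariant probability measure with $\mu(Z\setminus A)=1$. At $\mu$-almost every point, the first $k$ Lyapunov exponents of $F$ are at least $\log\kappa_Z$, and the other $n-k$ are equal to $-\infty$.
\end{proposition}

\begin{proof}
The last $n-k$ exponents are $-\infty$ because $\rank DF\le k$ on $Z$.

Lift $\mu$ to $X$ and take a limit of the Ces\`aro averages of its images under $g$. This gives a $g$-invariant probability measure $\tilde\mu$ with $\nu_*\tilde\mu=\mu$. We have $\delta>0$ almost everywhere. By Poincar\'e recurrence and \eqref{trap}, $\tilde\mu(X_{\eta_0})=1$. By Proposition \ref{near}(a), an orbit which stays in $\{\delta>0\}$ visits $\{e_g\ge2\}$ only finitely many times. So, again by recurrence, $e_g=1$ almost everywhere.

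\emph{Almost every branch is smooth.} Let $X^*$ be the set of $x$ such that $Z_x$ is smooth. It is the open subset of $\Reg X$ on which $\nu$ is an immersion. Consider a backward orbit $(y_m)_{m\ge0}$, with $g(y_{m+1})=y_m$, along which $e_g=1$. Identify the analytic local rings $\mathcal O_{X,y_m}$ with $\mathcal O_{X,y_0}$ by means of $g^m$. The local rings $R_m$ of the germs $Z_{y_m}$ then form an increasing sequence
\[R_0\subset R_1\subset\dots\subset\mathcal O_{X,y_0}.\]
As $\mathcal O_{X,y_0}$ is a finite module over the Noetherian ring $R_0$, this sequence is stationary. So for large $m$, the map $F:Z_{y_{m+1}}\to Z_{y_m}$ is an isomorphism. The Zariski tangent space of $Z_{y_m}$ then lies in the image of $D_{\nu(y_{m+1})}F$, and has dimension at most $k$. Hence $y_m\in X^*$ for all large $m$. Poincar\'e recurrence in the natural extension of $(g,\tilde\mu)$ now gives $\tilde\mu(X^*)=1$.

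\emph{Expansion.} Almost every $x$ has the following properties: it belongs to $X^*\cap X_{\eta_0}$; we have $e_{g^m}(x)=1$ for all $m$; and, if $\sigma$ is the open simplex containing $x$, then $g^m(x)\in\sigma$ and $g^m(x)\to x$ along some sequence of times $m\to\infty$. The last property is Poincar\'e recurrence for the intersections of the simplices with the sets of a countable basis.

Fix such a point $x$, and a coordinate ball $O\subset X^*\cap\St\sigma\cap W(x,r)$ centered at $x$. Let $m$ be a large time in the sequence. By Lemma \ref{star}, the component of $g^{-m}(\St\sigma)$ containing $x$ has degree one. So $g^m$ has a holomorphic section $\tau_m$ over $O$ with $\tau_m(g^m(x))=x$. Since $\tau_m(O)\subset V_m(\tau_m(x),r)$, Proposition \ref{shrink} and Cauchy's estimates give
\[\|D_{g^m(x)}(\nu\circ\tau_m)\|\le C_x\kappa_Z^{-m}.\]
On the other hand,
\[D_{\nu(x)}F^m\circ D_{g^m(x)}(\nu\circ\tau_m)=D_{g^m(x)}\nu,\]
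and the right-hand side tends to the injective map $D_x\nu$. Hence $D_{\nu(x)}F^m$ expands a $k$-dimensional subspace by at least $c_x\kappa_Z^m$, with $c_x>0$. So $s_k(D_{\nu(x)}F^m)\ge c_x\kappa_Z^m$ for infinitely many $m$. Since the limit defining the $k$-th exponent exists almost everywhere, it is at least $\log\kappa_Z$.
\end{proof}

\subsection{The uniform lower bound}
When $Z$ is a superattracting point, we set $A(Z)=\emptyset$. All exponents at such a point are $-\infty$. Let $\mathcal Z$ be the smallest family of subvarieties which contains $\PP^n$ and which contains, with each member $Z$, the irreducible components of $A(Z)$. By Proposition \ref{near}, it is a finite family of superattracting subvarieties. The sets $Z\setminus A(Z)$, $Z\in\mathcal Z$, cover $\PP^n$: given a point, take a minimal member containing it.

\begin{proof}[Proof of Theorem \ref{main}]
For $Z\in\mathcal Z$ of positive dimension, let $f^{p_Z}$ be the iterate used in Proposition \ref{near}. Set
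\[\kappa=\min_Z\kappa_Z^{1/p_Z}>1.\]
Let $\mu$ be an ergodic $f$-invariant probability measure, and choose $Z\in\mathcal Z$ with $\mu(Z\setminus A(Z))>0$. If $Z$ is a point, all exponents of $\mu$ are $-\infty$. Otherwise, $Z$ and $A(Z)$ are forward invariant under $f^{p_Z}$, so the normalized restriction of $\mu$ to $Z\setminus A(Z)$ is $f^{p_Z}$-invariant. The exponents of $f^{p_Z}$ are $p_Z$ times those of $f$. By Proposition \ref{exponents}, the measure $\mu$ has exactly $\dim Z$ finite exponents, and they are at least $\log\kappa$. This proves (2). Assertion (1) is the case of a measure equidistributed on a cycle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{expanding}]
The functions $u_m(z)=\log\|(D_zf^m)^{-1}\|$ are continuous on $K$ and satisfy $u_{m+l}\le u_m+u_l\circ f^m$. For such a sequence, $\lim\frac1m\max_Ku_m$ is the supremum of $\lim\frac1m\int u_m\,d\mu$ over the ergodic measures $\mu$ on $K$ \cite{Sch98}. The latter limit is $-\chi_n(\mu)$. It is finite because $K\cap C_f=\emptyset$, so it is at most $-\log\kappa$ by Theorem \ref{main}.
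\end{proof}

\subsection{The non-wandering set}
We need one more consequence of Proposition \ref{shrink}. We return to the notation of Section \ref{sec:away}, for a superattracting subvariety $Z$ of positive dimension.

\begin{lemma}\label{dense}
Let $x\in X$ be a point whose orbit stays in $X_{\eta_0}$. Then $\dist_X(x,g^{-m}(y))\to0$ for every $y$ with $\delta(y)>0$. Moreover, $x$ is a limit of periodic points of $g$ lying in $\{\delta>0\}$.
\end{lemma}

\begin{proof}
The set $\{\delta>0\}$ is connected, so $X_{\eta_0}\cup\{y\}$ lies in a connected compact subset of some $X_\eta$. Cover this subset by finitely many sets $W(y_i,r)$, say $s$ of them, where $y_i\in X_\eta$ and $r$ is given by Proposition \ref{shrink} for $\eta$. A chain of at most $s$ of these sets joins $g^m(x)$ to $y$. Pull it back by $g^m$, one set at a time, starting from $x$. We obtain a connected set $E_m$ which contains $x$ and meets $g^{-m}(y)$, and $|E_m|\to0$ by Proposition \ref{shrink}. This proves the first assertion.

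Now take $y=x$ and $W_0=W(x,\rho)$, with $\rho\le r$ arbitrarily small. By the first assertion and Proposition \ref{shrink}, for some large $m$ a component $W_1$ of $g^{-m}(W_0)$ lies in $W_0$. Inductively, since $g^m(W_j)=W_{j-1}\supset W_j$, some component $W_{j+1}$ of $g^{-m}(W_j)$ lies in $W_j$. The diameters of the sets $W_j$ tend to $0$. Their closures therefore shrink to a point of $\overline{W_0}$, which is fixed by $g^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We first show that every superattracting subvariety $Z'$ belongs to $\mathcal Z$. Let $Z$ be a minimal member of $\mathcal Z$ containing $Z'$, and suppose $Z'\ne Z$. By minimality, $Z'\not\subset A(Z)$. Choose an iterate $F$ satisfying Proposition \ref{near} for $Z$, and such that $F(Z')=Z'$ and $\rank DF\le\dim Z'$ on $Z'$. Take a backward orbit in $Z'$ of a point of $Z'\setminus A(Z)$. It stays in some $\nu(X_\eta)$. Averaging along it gives an $F$-invariant probability measure carried by $Z'\setminus A(Z)$. This measure has at most $\dim Z'<\dim Z$ finite exponents, contrary to Proposition \ref{exponents}.

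The image under $f$ of a superattracting subvariety is superattracting, so $f(A_k)=A_k$. The distance estimate of Lemma \ref{order} clearly holds for superattracting points too. Hence some iterate $F$ satisfies $\dist(F(z),A_k)\le C\dist(z,A_k)^2$ on $\PP^n$. It follows that the set $\mathcal B_k$ of points whose orbit converges to $A_k$ is open, and that the convergence is locally uniform. In particular, the points of $\mathcal B_k\setminus A_k$ are wandering.

The sets $K_k=A_k\setminus\mathcal B_{k-1}$ are thus compact, forward invariant and pairwise disjoint. If $z$ is non-wandering and $k$ is minimal with $z\in A_k$, then $z\in K_k$. So their union contains the non-wandering set, and every ergodic measure is carried by one of them. Each $K_k$ is covered by the sets $Z\setminus A(Z)$ with $\dim Z=k$. The proof of Theorem \ref{main} then shows that an ergodic measure on $K_k$ has exactly $k$ finite exponents. This proves (2).

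By (2), periodic points with exactly $k$ nonzero eigenvalues lie in $K_k$. For $k=0$ these are all the points of $K_0$. For $k\ge1$, let $z\in K_k$ lie on a superattracting subvariety $Z$ of dimension $k$, and write $z=\nu(x)$. Since $A(Z)\subset A_{k-1}$, property \eqref{trap} shows that the orbit of $x$ stays in $X_{\eta_0}$. By Lemma \ref{dense}, $z$ is a limit of periodic points in $Z\setminus A(Z)$. These have exactly $k$ nonzero eigenvalues by Proposition \ref{exponents}. This proves (3). It also completes the proof of (1), since limits of periodic points are non-wandering.

Finally, the measure of maximal entropy gives no mass to proper algebraic sets, and its support $J$ is totally invariant \cite{DS10}. By (1), $J\subset K_n$. Apply Lemma \ref{dense} with $Z=\PP^n$ and $y\in J$. It shows that every point of $K_n$ is a limit of preimages of $y$, so $K_n\subset J$. This proves (4).
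\end{proof}

\end{document}
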